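# Sum rules for the quantum-to-classical transition

Claude

*Autonomous unpublished manuscript*

**Abstract.** I determine how much nonclassical information about a $d$-level system can be held by the individual fragments of its environment. For any interaction, the channels to the fragments can be approximated by a single measurement on the system followed by state preparations, with diamond-norm errors that add up to at most $50d^2$. For states, the corresponding sum is at most $50d$. Both bounds are independent of the number and size of the fragments, and both are optimal up to a constant. The worst-case number of fragments with error above $\varepsilon$ is shown to be of order $d^2/\varepsilon$ for $\varepsilon\lesssim 1/d$ and, up to a factor $\ln^3 d$, of order $d/\varepsilon^2$ otherwise. The best previous bound was of order $d^4\ln d/\varepsilon^2$.

**Contents**

I. Introduction
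II. Basic formalism and concepts
III. Derivation of the sum rules
IV. Sequential monitoring by the environment
V. Models that attain the bounds
VI. Sum rules and quantum Darwinism

## I. Introduction

An observer rarely has access to the whole environment of a quantum system. What reaches the eye or a detector is a small *fragment*, such as a few of the photons that the system has scattered. The environment as a whole may hold a perfect image of the system's quantum state. Yet a typical fragment behaves as if the system had been measured and only the outcome had been passed on. This is the picture of *environmental monitoring* around which Schlosshauer [1] organizes his review of the quantum-to-classical transition.

The review supports this picture in two ways. It rewrites a general system–environment interaction as an unread indirect measurement, and it describes models in which many fragments record the same pointer observable. Neither argument says how accurate the picture is for an arbitrary interaction, and there are certainly exceptions: one fragment might simply receive the system's state. How many fragments can be exceptional, and by how much?

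We will show that the deviations from classical monitoring obey *sum rules* (Sec. II). All fragments draw on a common budget fixed by the dimension $d$ of the system. The average deviation of $n$ fragments therefore falls as $1/n$, however large the fragments are. We derive the sum rules in Sec. III, obtain a bound suited to coarse tolerances in Sec. IV, and give models that attain the bounds in Sec. V.

The role of environmental entanglement goes back to Zeh and Zurek [2], and that of redundant records to the program of quantum Darwinism [3]. Brandão, Piani, and Horodecki [4] proved that, for any dynamics, most fragments see approximately one and the same measurement, with an error of order $(d^6\ln d/n)^{1/3}$. Qi and Ranard [5] made the number of exceptional fragments independent of $n$. Corrêa, Lami, and Palazuelos [6] reduced this number, at tolerance $\varepsilon$, to $O(d^4\ln d/\varepsilon^2)$, and pointed out that the norm comparison underlying these proofs cannot be improved further. Systems of infinite dimension are treated in Refs. [7].

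Closely related are the de Finetti theorems for a system correlated in the same way with $n$ partners. Errors of order $1/n$ are known when the constant may depend on the dimension of the partners [8]. Without that dependence, the known rates are $\sqrt{\ln d/n}$ for restricted measurements [9] and $\sqrt{d/n}$ in trace distance. The latter follows, by purifying the partners, from a recent theorem of Jeronimo, Wu, and Xu [10, Theorem 1.4]. Our sum rule for states replaces it by the optimal rate $d/n$.

## II. Basic formalism and concepts

### A. Environmental monitoring and classical records

Consider a system $S$ of dimension $d\ge2$ and an environment $E=E_1\cdots E_n$. The fragments have arbitrary finite dimensions, and no symmetry among them is assumed. If $S$ and $E$ are initially uncorrelated, their evolution defines a channel $\Lambda$ from $S$ to $E$. Let $\Lambda_j$ be the reduced channel to $E_j$.

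A *classical model* of $\Lambda$ consists of one generalized measurement (POVM) $\{M_x\}$ on $S$, together with states $\sigma_{j,x}$ that serve as records of the outcome $x$. Its error on fragment $j$ is

$$
\varepsilon_j=\tfrac12\|\Lambda_j-\mathcal E_j\|_\diamond,\qquad
\mathcal E_j(\rho)=\sum_x \operatorname{Tr}(M_x\rho)\,\sigma_{j,x}. \tag{1}
$$

The diamond norm allows the two channels to be compared on any input, including inputs entangled with a reference. Note that the measurement is the same for all fragments.

There is a static counterpart. A classical model of a state $\rho_{SE}$ consists of one ensemble $\{p_x,\rho_x\}$ with $\sum_xp_x\rho_x=\rho_S$, together with records $\sigma_{j,x}$. Its errors are

$$
\varepsilon_j=\tfrac12\Big\|\rho_{SE_j}-\sum_xp_x\,\rho_x\otimes\sigma_{j,x}\Big\|_1. \tag{2}
$$

### B. Sum rules and the number of nonclassical fragments

We can now state our results. *Every state $\rho_{SE}$ has a classical model with*

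$$
\sum_{j=1}^n\varepsilon_j\le 50\,d, \tag{3}
$$

*and every channel $\Lambda$ has a classical model with*

$$
\sum_{j=1}^n\varepsilon_j\le 50\,d^2. \tag{4}
$$

*Moreover, for every integer $1\le q\le n$, every channel has a classical model with*

$$
\sum_{q\text{ largest}}\varepsilon_j\le 6000\,\ln^{3/2}(4d)\,\sqrt{qd}. \tag{5}
$$

The right-hand side of Eq. (3) cannot be lowered below $(d-1)/2$ once $n\ge d-1$. That of Eq. (4) cannot be lowered below $\lfloor d/2\rfloor^2/4$ once $n\ge\lfloor d/2\rfloor^3$.

If all the $\rho_{SE_j}$ coincide, Eq. (3) says that an $n$-extendible state lies within trace distance $50d/n$ of a separable state. Here $d$ is the dimension of the system that is *not* extended.

Let $N(d,\varepsilon)$ be the smallest number such that every channel, with any number of fragments, has a classical model in which at most $N(d,\varepsilon)$ errors exceed $\varepsilon$. *For $0<\varepsilon\le1/8$,*

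$$
\frac1{768}\min\Big\{\frac d{\varepsilon^2},\frac{d^2}{\varepsilon}\Big\}
\le N(d,\varepsilon)\le
\min\Big\{\frac{C\,d\ln^3(4d)}{\varepsilon^2},\frac{50\,d^2}{\varepsilon}\Big\}, \tag{6}
$$

*where $C=6000^2$.* The second upper bound is immediate from Eq. (4). For the first, take $q=\lceil Cd\ln^3(4d)/\varepsilon^2\rceil$. Either there are fewer than $q$ fragments, or Eq. (5) shows that the $q$th largest error is at most $\varepsilon$. The lower bounds are proved in Sec. V. None of the constants has been optimized.

### C. Reduction to an eigenvalue problem

Call $K=X+\sum_jh_j$ a *star Hamiltonian* if $X$ is a Hermitian operator on $S$ and each $h_j$ is a Hermitian operator on $SE_j$. Let $\lambda_{\rm prod}(K)$ be its largest expectation value in a product state of $S,E_1,\dots,E_n$, and define

$$
\operatorname{gap}(K)=\lambda_{\max}(K)-\lambda_{\rm prod}(K).
$$

For vectors $u,v$ of $S$, not necessarily normalized, we write $K_{uv}=\langle u|K|v\rangle$. This is an operator on $E$. Since $K_{uu}$ is a sum of terms acting on different fragments,

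$$
\lambda_{\rm prod}(K)=\max_{\|u\|=1}\lambda_{\max}(K_{uu})
=\max_{\|u\|=1}\Big[X_{uu}+\sum_j\lambda_{\max}\big((h_j)_{uu}\big)\Big]. \tag{7}
$$

A standard duality argument (compare Ref. [10]) relates classical models to such gaps. Let $J$ be either the state $\rho_{SE}$ or the Choi operator $\sum_{ab}|a\rangle\langle b|\otimes\Lambda(|a\rangle\langle b|)$. In the second case $J_S=I$ and $\operatorname{Tr}J=d$. Classical models correspond to the compact convex set $\mathcal S$ of operators

$$
\sigma=\sum_xA_x\otimes\sigma_{1,x}\otimes\cdots\otimes\sigma_{n,x},\qquad A_x\ge0,\quad \sum_xA_x=J_S,
$$

where $A_x=p_x\rho_x$ or $A_x=M_x^T$.

The left-hand sides of Eqs. (3)–(5) all have the form $\max_{H\in\mathcal T}\operatorname{Tr}[H(J-\sigma)]$, where $\mathcal T$ is a compact convex set of operators $H=\sum_jh_j$:

- For Eq. (3), the constraint is $0\le h_j\le I$.
- For Eq. (4), it is $0\le h_j\le r_j\otimes I$ for some $r_j\ge0$ on $S$ with $\operatorname{Tr}r_j\le1$. This is Watrous's expression for half the diamond distance between two channels [11].
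- For Eq. (5), we require in addition that $\sum_j\operatorname{Tr}r_j\le q$.

Let us enforce the constraint $\sigma_S=J_S$ by a Hermitian multiplier $Y$ on $S$. The minimax theorem [12] gives

$$
\max_{\sigma\in\mathcal S}\operatorname{Tr}(H\sigma)=\inf_Y\big[\operatorname{Tr}(YJ_S)+\lambda_{\rm prod}(H-Y)\operatorname{Tr}J\big].
$$

The bracket is unchanged when a constant is added to $Y$. A second use of the minimax theorem therefore yields

$$
\min_{\sigma\in\mathcal S}\max_{H\in\mathcal T}\operatorname{Tr}[H(J-\sigma)]
=\sup\big\{\operatorname{Tr}[(H-Y)J]:\ H\in\mathcal T,\ \lambda_{\rm prod}(H-Y)=0\big\}. \tag{8}
$$

Each trace on the right is at most $\operatorname{gap}(H-Y)\operatorname{Tr}J$. Both sum rules thus follow from a single inequality: *for every star Hamiltonian with $0\le h_j\le I$ and arbitrary $X$,*

$$
\operatorname{gap}(K)\le50\,d. \tag{9}
$$

## III. Derivation of the sum rules

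Fix $d$ and $n$. Let $\Gamma$ be the supremum of $\operatorname{gap}(K)$ over the Hamiltonians in Eq. (9), with all fragment dimensions allowed. Clearly $\Gamma\le n$. Shifting and rescaling the local terms shows that, for any star Hamiltonian $R=R_S+\sum_jR_j$,

$$
R_{vv}\ge0\ \text{ for all }v\quad\text{and}\quad\|R_j\|\le\eta\ \text{ for all }j
\qquad\Longrightarrow\qquad R\ge-2\eta\,\Gamma. \tag{10}
$$

Our strategy is to use Eq. (10) on a small error term, and so to bound $\Gamma$ by a multiple of $d$ plus a fraction of $\Gamma$ itself.

Take $K$ as in Eq. (9), with gap $\gamma$, and put

$$
W=\lambda_{\rm prod}(K)-K=W_S+\sum_jw_j,\qquad w_j=\tfrac12-h_j.
$$

Then $\|w_j\|\le\frac12$, we have $W_{uu}\ge0$ for all $u$, and there is a unit vector $\psi=\sum_a|a\rangle\otimes\psi_a$ with $W\psi=-\gamma\psi$.

Positivity on product vectors and positivity on all vectors are known in complex geometry as Griffiths and Nakano positivity. The identity we use next is an elementary case of the Bochner–Kodaira–Nakano identity from that subject [13]. Equation (9) can also be viewed as a relative of the sharp Gårding inequality for matrix symbols [14].

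### A. Filtered states and a curvature identity

Let $u\in\mathbb C^d$ and $t=\|u\|^2$. We apply to the environment the filter

$$
G(u)=f(t)\,e^{-W_{uu}},\qquad f(t)=(1-4t)^{3d},
$$

for $t<1/4$, and set $G=0$ otherwise. With $\phi(u)=G(u)^{1/2}\psi$, we define averages by

$$
\langle\!\langle O\rangle\!\rangle=\frac{\int du\,\langle\phi(u)|O(u)|\phi(u)\rangle}{\int du\,\|\phi(u)\|^2},
$$

where $du$ is Lebesgue measure on the ball $t<1/4$.

Write $\partial_b=\partial/\partial u_b$ and $\bar\partial_a=\partial/\partial\bar u_a$. The *curvature* of a positive definite operator function $g(u)$ is the Hermitian operator

$$
\Theta[g]=\sum_{ab}|a\rangle\langle b|\otimes g^{-1/2}\big(\bar\partial_ag\;g^{-1}\,\partial_bg-\bar\partial_a\partial_bg\big)g^{-1/2}.
$$

The filter is twice continuously differentiable and has compact support, so $\bar\partial_a\partial_bG$ integrates to zero. What remains of $\int\langle\phi|\Theta[G]|\phi\rangle$ is the integral of $\|G^{-1/2}\sum_b(\partial_bG)\psi_b\|^2$. Hence

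$$
\langle\!\langle\Theta[G]\rangle\!\rangle\ge0. \tag{11}
$$

The curvature of a tensor product is the sum of the curvatures of its factors, because the cross terms cancel. Since $G$ is a product over fragments, it suffices to consider one of them, and we drop the index $j$. Put

$$
V=w_{uu},\qquad g=e^{-V},\qquad O(s)=e^{sV}Oe^{-sV}.
$$

Throughout, $s$ and $s'$ range over $[-\frac12,\frac12]$. Duhamel's formula gives

$$
\begin{aligned}
g^{-1/2}(\partial_bg)g^{-1/2}&=-\int ds\,w_{ub}(s),\qquad
g^{-1/2}(\bar\partial_ag)g^{-1/2}=-\int ds\,w_{au}(s),\\
g^{-1/2}(\bar\partial_a\partial_bg)g^{-1/2}&=-\int ds\,w_{ab}(s)
+\iint_{s>s'}ds\,ds'\,\big\{w_{au}(s)w_{ub}(s')+w_{ub}(s)w_{au}(s')\big\}.
\end{aligned}
$$

It follows that $\Theta[g]=\bar w+Q$, where

$$
\bar w=\int ds\,w(s),\qquad
Q=\sum_{ab}|a\rangle\langle b|\otimes\iint_{s<s'}ds\,ds'\,\big[w_{au}(s),w_{ub}(s')\big]. \tag{12}
$$

Including the scalar factors of $G$, we obtain

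$$
\Theta[G]=\Theta[f]+W_S+\sum_j(\bar w_j+Q_j). \tag{13}
$$

The eigenvalue equation supplies a very similar operator. Define $\hat w=\frac12[w(\frac12)+w(-\frac12)]$ and $\hat W=W_S+\sum_j\hat w_j$. Then $\hat W$ is the Hermitian part of $G^{1/2}WG^{-1/2}$, so that for every $u$

$$
\langle\phi|\hat W|\phi\rangle=-\gamma\|\phi\|^2. \tag{14}
$$

We will also need three averages:

$$
\langle\!\langle t\rangle\!\rangle\le\tfrac1{16},\qquad
\langle\!\langle\Theta[f]\rangle\!\rangle\le22.4\,d,\qquad
\langle\!\langle W_{uu}\rangle\!\rangle\le d. \tag{15}
$$

To prove them, fix the direction $e=u/\sqrt t$. The weight of $t$ is $t^{d-1}f(t)m(t)$, where $m(t)=\langle\psi|\exp(-tW_{ee})|\psi\rangle$. Because $W_{ee}\ge0$, the function $m$ is nonincreasing. The mean of an increasing function of $t$ can therefore only grow if $m$ is omitted, in which case $4t$ has the beta distribution with parameters $(d,3d+1)$.

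The mean of this distribution is $d/(4d+1)$, which gives the first bound. For the second, direct differentiation gives

$$
\Theta[f]=\frac{12d}{1-4t}+\frac{48d\,|u\rangle\langle u|}{(1-4t)^2}\le\frac{12d}{(1-4t)^2}.
$$

The beta mean of the right-hand side is $16d(4d-1)/(3d-1)\le22.4d$. The third bound follows from an integration by parts, using $f'\le0$:

$$
-\int t^df\,m'\,dt=\int(t^df)'\,m\,dt\le d\int t^{d-1}f\,m\,dt.
$$

### B. Estimates for a single fragment

We compare Eqs. (13) and (14) by means of the Hermitian operators

$$
D=(1+3t)(\hat w-w)-(\bar w-w)-Q.
$$

We claim that, for $0<t\le1/4$ and every unit vector $v$,

$$
\|D_j\|\le0.4\,t,\qquad \sum_j(D_j)_{vv}\ge-3t\,W_{vv}-6\,W_{uu}. \tag{16}
$$

The number of fragments does not appear in the second bound.

Consider first the norm. The spectrum of $V$ lies in an interval of length $t$. Thus $\|w(s)\|\le e^{t/2}/2$, and the commutator series gives

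$$
\|\hat w-w\|,\ \|\bar w-w\|\le\tfrac12\big[\cosh(t/2)-1\big]\le0.064\,t^2.
$$

Now let $\chi=\sum_a|a\rangle\otimes\chi_a$ be a unit vector. In the expectation value of the integrand of $Q$, the first ordering is $\langle\chi|w(s)|u\rangle\langle u|w(s')|\chi\rangle$, of modulus at most $te^t/4$. The second ordering is

$$
\sum_{ab}\big\langle w_{bu}(-s')\chi_a\,\big|\,w_{au}(s)\chi_b\big\rangle.
$$

It obeys the same bound by the Cauchy–Schwarz inequality, since $\sum_a\|w_{au}(s)x\|^2=\|w(s)(u\otimes x)\|^2$. The region of integration has area $1/2$, so $\|Q\|\le te^t/4\le0.33t$. Altogether, $\|D\|\le2.75\times0.064t^2+0.33t\le0.4t$.

For the second bound in Eq. (16), define for any vector $y$ of $S$

$$
p(y)=w_{yy}-\lambda_{\min}(w_{yy}),\qquad 0\le p(y)\le\|y\|^2.
$$

The smallest eigenvalues of terms on different fragments add. Since $W_{yy}\ge0$, this implies $\sum_jp_j(y)\le W_{yy}$. With $\omega$ running over $\{\pm1,\pm i\}$, put

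$$
A=p(e),\qquad B=p(v),\qquad P=\tfrac14\sum_\omega p(e+\omega v),\qquad z=\tfrac14\sum_\omega\bar\omega\,p(e+\omega v).
$$

Then $0\le A,B\le1$ and $0\le P\le2$, and

$$
\sum_jA_j\le W_{ee},\qquad\sum_jB_j\le W_{vv},\qquad\sum_jP_j\le W_{ee}+W_{vv}. \tag{17}
$$

Up to additive multiples of the identity, $V=tA$, $w_{vv}=B$, and $w_{ev}=z$. These multiples drop out of $D_{vv}$. In particular,

$$
Q_{vv}=t\iint_{s<s'}ds\,ds'\,[z^\dagger(s),z(s')].
$$

The Cauchy–Schwarz inequality gives $|\langle x'|z|x\rangle|\le\|P^{1/2}x'\|\,\|P^{1/2}x\|$. Hence $\|zx\|$ and $\|z^\dagger x\|$ are both at most $\sqrt2\,\|P^{1/2}x\|$. We also have $\|(e^{stA}-1)x\|\le\theta\|A^{1/2}x\|$ with $\theta=e^{1/8}-1$. Therefore

$$
\|z(s)x\|^2\le2e^{1/4}\big(\|P^{1/2}x\|+\sqrt2\,\theta\|A^{1/2}x\|\big)^2
\le2e^{1/4}(1+2\theta^2)\,\langle x|P+A|x\rangle,
$$

and likewise for $z^\dagger(s)$. The numerical factor is below $2.7$. Counting two orderings and the area $1/2$, we find

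$$
Q_{vv}\le2.7\,t\,(P+A). \tag{18}
$$

For the other terms of $D_{vv}$ we use the identity

$$
\tfrac12[B(s)+B(-s)]=\cosh(stA)\,B\cosh(stA)-\sinh(stA)\,B\sinh(stA).
$$

Let $c_1=\cosh(t/2)-1$ and $c_2=\sinh(t/2)$. Then $\|[\cosh(stA)-1]x\|\le c_1\|A^{1/2}x\|$ and $\|\sinh(stA)x\|\le c_2\|A^{1/2}x\|$. Expanding the identity gives

$$
\pm\big\{\tfrac12[B(s)+B(-s)]-B\big\}\le(c_1+c_1^2+c_2^2)(A+B)\le0.4\,t^2(A+B).
$$

This bound applies both to $(\hat w-w)_{vv}$ and to $(\bar w-w)_{vv}$. Since $(2+3t)\,0.4t^2\le0.3t$, combining it with Eq. (18) yields

$$
D_{vv}\ge-2.7t\,(P+A)-0.3t\,(A+B).
$$

By Eq. (17), the sum over fragments is at least $-3tW_{vv}-5.7tW_{ee}$. As $tW_{ee}=W_{uu}\ge0$, this proves Eq. (16).

### C. A self-consistent bound

For each fixed $u$, consider the star Hamiltonian

$$
R=3t\,W+6\,I\otimes W_{uu}+\sum_jD_j.
$$

By Eq. (16), $R_{vv}\ge0$ for all $v$, and its local terms have norm at most $(1.5+3+0.4)t=4.9t$. Equation (10) then gives $R\ge-9.8\,t\,\Gamma$.

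On the other hand, Eq. (13) can be written as

$$
\Theta[G]=\Theta[f]+(1+3t)\hat W+6\,I\otimes W_{uu}-R.
$$

We average this equation and use Eqs. (11), (14), and (15). Since $\gamma\le\Gamma$,

$$
0\le28.4\,d-\gamma+\langle\!\langle t\rangle\!\rangle(9.8\,\Gamma-3\gamma)\le28.4\,d-\gamma+\frac{9.8\,\Gamma-3\gamma}{16}.
$$

Letting $\gamma$ approach the finite supremum $\Gamma$, we obtain $0.575\,\Gamma\le28.4\,d$. Thus $\Gamma<50d$. This proves Eq. (9), and with it the sum rules (3) and (4).

## IV. Sequential monitoring by the environment

In deriving Eq. (4) we used only $h_j\le I$. But the constraint $\operatorname{Tr}r_j\le1$ also says that no single fragment can couple strongly to many states of the system. We now exploit this fact to obtain Eq. (5).

Let $n$ be even, $\kappa\ge2$, and $\ell=\ln(4d)$. Consider the star Hamiltonians

$$
K=X+\frac1n\sum_jh_j,\qquad -I\le X\le0,\quad 0\le h_j\le r_j\otimes I,\quad \operatorname{Tr}r_j\le\kappa,\quad\frac1n\sum_jr_j\le I. \tag{19}
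$$

We will show that they satisfy

$$
\operatorname{gap}(K)\le2000\,\ell^{3/2}\sqrt{\kappa/n}. \tag{20}
$$

The idea is to apply the terms of $K$ one at a time, in random order, as in Oja's stochastic power method [15]. Because no fragment is used twice, each step can be represented by a measurement. The growth of the state is then governed by $\lambda_{\rm prod}$ rather than $\lambda_{\max}$. Measuring randomly chosen fragments is also central to Refs. [4,16], and stochastic representations in terms of mean-field trajectories appear in Ref. [17].

Below we write $h_j=r_j^{1/2}h_j'r_j^{1/2}$ with $0\le h_j'\le I$.

### A. Random removal of fragments

Let $j_1,j_2,\dots$ be a uniformly random ordering of the fragments. Let $U_i$ be the set of fragments still unused after $i$ steps, and define

$$
K_i=X+\frac1{n-i}\sum_{j\in U_i}h_j,\qquad i\le n/2.
$$

We have $h_j^2\le\kappa h_j$, and the variance of a sample mean is no larger without replacement than with it. Hence, for any fixed unit vector $\psi$,

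$$
\mathbb E\,\|(K_i-K)\psi\|^2\le2\kappa/n. \tag{21}
$$

We also need to control $\lambda_{\rm prod}(K_i)$. Put $\mu_j(u)=\lambda_{\max}((h_j)_{uu})$ and

$$
Z_i=\max_{\|u\|\le1}\Big[\frac1{n-i}\sum_{j\in U_i}\mu_j(u)-\frac1n\sum_j\mu_j(u)\Big].
$$

By Eq. (7), $\lambda_{\rm prod}(K_i)\le\lambda_{\rm prod}(K)+Z_i$. For each $u$ the bracket is a martingale in $i$, so $Z_i$ is a nonnegative submartingale.

The random half $U_{n/2}$ can be generated by pairing the fragments at random and tossing a coin for each pair. Treating the two members of the pairs separately and using Jensen's inequality, we get

$$
\mathbb EZ_{n/2}\le\frac2n\,\mathbb E\max_u\sum_js_j\mu_j(u)\le\frac{\sqrt{2\pi}}n\,\mathbb E\max_u\sum_jg_j\mu_j(u).
$$

Here the $s_j$ are independent random signs and the $g_j$ are independent standard Gaussians.

The next step is a vector-contraction argument in the spirit of Ref. [18]. The operator $\Delta_j=r_j^{1/2}(|u\rangle\langle u|-|v\rangle\langle v|)r_j^{1/2}$ has rank at most two, so

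$$
|\mu_j(u)-\mu_j(v)|\le\|\Delta_j\|_1\le\sqrt2\,\|\Delta_j\|_2.
$$

The Sudakov–Fernique inequality [19] states that, of two centered Gaussian processes, the one with larger increment variances has the larger expected supremum. It gives

$$
\mathbb E\max_u\sum_jg_j\mu_j(u)\le\sqrt2\;\mathbb E\|\mathsf G\|,\qquad \mathsf G=\sum_jr_j^{1/2}\mathsf G_jr_j^{1/2}.
$$

The $\mathsf G_j$ are independent Hermitian matrices, standard Gaussian with respect to the Hilbert–Schmidt inner product.

A centered Gaussian Hermitian $d\times d$ matrix satisfies $\mathbb E\|\mathsf G\|\le\sqrt{2\ln(2d)\|\mathbb E\mathsf G^2\|}$ [20]. In our case $\mathbb E\mathsf G^2=\sum_jr_j\operatorname{Tr}r_j\le n\kappa$. Thus $\mathbb EZ_{n/2}\le\sqrt{8\pi\kappa\ell/n}$, and Doob's maximal inequality yields

$$
\operatorname{Prob}\Big(\max_{i\le n/2}Z_i>\delta\Big)\le\frac1{64},\qquad\delta=64\sqrt{8\pi\kappa\ell/n}. \tag{22}
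$$

### B. Replacing an interaction by a measurement

For each $j$ and $u$, there are a finite POVM $\{F_x\}$ on $E_j$ and vectors $\xi_x$ of $S$ such that, for all $\chi$,

$$
h_j(u\otimes\chi)=\sum_x\xi_x\otimes F_x\chi,\qquad\|\xi_x\|^2\le4\kappa\,\langle u|r_j|u\rangle. \tag{23}
$$

To construct them, diagonalize $r_j=\sum_a\pi_a|a\rangle\langle a|$ and let $c=\|r_j^{1/2}u\|$. The case $c=0$ is trivial. Otherwise the operators $C_a=\langle a|h_j'r_j^{1/2}|u\rangle/c$ satisfy $\sum_aC_a^\dagger C_a\le I$. For $\omega\in\{\pm1,\pm i\}^d$, put

$$
F_\omega=\frac1{2\cdot4^d}\Big(I+\sum_a\bar\omega_aC_a\Big)^\dagger\Big(I+\sum_a\bar\omega_aC_a\Big),\qquad
\xi_\omega=2c\sum_a\sqrt{\pi_a}\,\omega_a|a\rangle.
$$

Then $\sum_\omega F_\omega=\frac12(I+\sum_aC_a^\dagger C_a)\le I$ and $\sum_\omega\omega_aF_\omega=C_a/2$. One further outcome, with $\xi=0$, completes the POVM and establishes Eq. (23).

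We will also use the following consequence of the Cauchy–Schwarz inequality, valid for any POVM and any vectors $u_x$:

$$
\Big\|\sum_xu_x\otimes F_x\chi\Big\|^2\le\sum_x\|u_x\|^2\langle\chi|F_x|\chi\rangle. \tag{24}
$$

### C. Survival and decay of the top eigenvector

Let $\Gamma_*$ be the supremum of the gap over the class (19), at fixed $d$, $n$, and $\kappa$. Note that $\Gamma_*\le1$. Suppose, contrary to Eq. (20), that $\Gamma_*>2000\,\ell^{3/2}\sqrt{\kappa/n}$. Set

$$
\alpha=\frac1{36\ell},\qquad k=\lfloor\alpha n\rfloor,\qquad\tau=\frac{2\ell}{\Gamma_*},\qquad\eta=\frac\tau k.
$$

The supposition implies $k\ge n/(72\ell)$ and $\tau<10^{-3}\sqrt{n/(\kappa\ell)}$. Consequently,

$$
2\tau\delta+6\tau\alpha\Gamma_*+20\kappa\tau^2/k\le0.65+\tfrac13+0.01<\ln4,\qquad\tau\sqrt{2\kappa/n}\le\tfrac18. \tag{25}
$$

Choose $K$ in the class with gap $\gamma\ge(1-\alpha)\Gamma_*$. Let $\psi$ be a normalized eigenvector for $\lambda=\lambda_{\max}(K)$, and note that $\|X-\lambda\|\le2$. Let $T$ be the first $i<k$ with $Z_i>\delta$, or $T=k$ if there is none. Starting from $\Psi_0=\psi$, define

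$$
\Psi_{i+1}=L_{j_{i+1}}\Psi_i\quad(i<T),\qquad L_j=I+\eta(X-\lambda+h_j),
$$

and keep $\Psi_i=\Psi_T$ for $i\ge T$. Given the first $i$ choices, the mean of $L_{j_{i+1}}$ is $I+\eta(K_i-\lambda)$.

First, *the norm stays bounded.* The operator $(1-i/n)K_i$ belongs to the class (19), so $\operatorname{gap}(K_i)\le(1+2\alpha)\Gamma_*$. For $i<T$ this gives $K_i-\lambda\le\delta+3\alpha\Gamma_*$. The average of $(X-\lambda+h_j)^2$ over $U_i$ is at most $8+4\kappa\le20\kappa$. Each step therefore multiplies the mean squared norm by at most $1+2\eta(\delta+3\alpha\Gamma_*)+20\kappa\eta^2$. By Eq. (25),

$$
\mathbb E\|\Psi_i\|^2\le4\qquad(i\le k). \tag{26}
$$

Second, *the overlap with $\psi$ survives.* Using $(K_i-\lambda)\psi=(K_i-K)\psi$ together with Eqs. (21), (25), and (26), we find

$$
\operatorname{Re}\mathbb E\langle\psi|\Psi_k\rangle
=1+\eta\sum_{i<k}\operatorname{Re}\mathbb E\big[\mathbf 1_{T>i}\langle\psi|K_i-K|\Psi_i\rangle\big]
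\ge1-2\tau\sqrt{2\kappa/n}\ge\tfrac34. \tag{27}
$$

Third, *the state decays unless the process is stopped early.* Start from a vector $u\otimes\chi$, where $\chi$ may be entangled across the fragments. By Eq. (23),

$$
L_j(u\otimes\chi)=\sum_xu_x\otimes F_x\chi,\qquad u_x=u+\eta\big[(X-\lambda)u+\xi_x\big].
$$

Expanding $\|u_x\|^2$ gives the operator inequality

$$
\sum_x\|u_x\|^2F_x\le\|u\|^2+2\eta\,(X-\lambda+h_j)_{uu}+\eta^2\big(8\|u\|^2+8\kappa\langle u|r_j|u\rangle\big).
$$

For $i<T$ we have $(K_i-\lambda)_{uu}\le-(\gamma-\delta)\|u\|^2$, and the average of $r_j$ over $U_i$ is at most $2$. The average of the right-hand side over $j\in U_i$ is therefore at most

$$
\exp\big[-2\eta(\gamma-\delta)+20\kappa\eta^2\big]\,\|u\|^2. \tag{28}
$$

We now iterate, applying the same construction to each $u_x$. Successive steps act on different fragments. The products $F_{x_1}\otimes\cdots\otimes F_{x_i}$ thus form a POVM, even though each factor depends on the earlier outcomes.

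For the same reason, the bound (28) remains valid when multiplied by these positive operators. Since $T$ depends only on the ordering, the mean of

$$
\mathbf 1_{T\ge i}\sum_{x_1,\dots,x_i}\|u_{x_1\cdots x_i}\|^2\,\langle\chi|F_{x_1}\otimes\cdots\otimes F_{x_i}|\chi\rangle
$$

is multiplied at each step by at most the exponential in Eq. (28).

We apply Eq. (24) after $k$ steps. Writing $\psi=\sum_a|a\rangle\otimes\psi_a$ as a sum of $d$ such starting vectors costs a factor $d$. Using Eq. (25) and $\tau\gamma\ge\ell$, we arrive at

$$
\mathbb E\big[\mathbf 1_{T=k}\|\Psi_k\|^2\big]\le4d\,e^{-2\tau\gamma}\le\frac1{4d}. \tag{29}
$$

Finally, Eqs. (22), (26), and (29) give

$$
\mathbb E\|\Psi_k\|\le\sqrt{4\operatorname{Prob}(T<k)}+\frac1{2\sqrt d}\le\frac14+\frac1{2\sqrt2}<\frac34.
$$

This contradicts Eq. (27), and so Eq. (20) holds.

### D. Application to channels

We return to Eq. (8), with $\operatorname{Tr}r_j\le1$ and $\sum_j\operatorname{Tr}r_j\le q$. By adding a one-dimensional fragment, we may assume that $n$ is even.

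The conditions $H\ge0$ and $\lambda_{\rm prod}(H-Y)=0$ imply $Y\ge0$. Since $\operatorname{Tr}(HJ)\le q$, we need only consider $\operatorname{Tr}Y\le q$. Define

$$
\Omega=Y+\sum_jr_j+\frac qd\,I,\qquad K=\Omega^{-1/2}(H-Y)\,\Omega^{-1/2}.
$$

Then $\operatorname{Tr}\Omega\le3q$ and $\lambda_{\rm prod}(K)=0$. Moreover, $K$ has the form (19), with $r_j$ replaced by $n\Omega^{-1/2}r_j\Omega^{-1/2}$ and with $\kappa=nd/q$. Equation (20) gives

$$
\operatorname{Tr}[(H-Y)J]\le\operatorname{gap}(K)\operatorname{Tr}\Omega\le6000\,\ell^{3/2}\sqrt{qd}.
$$

This proves Eq. (5).

## V. Models that attain the bounds

In both of the following models we use a Hermitian operator $Z$ with $\|Z\|\le1$ that is nonnegative on product states. Any state with $\langle Z\rangle\le-y$ then has trace distance at least $y/2$ from all separable states. The resulting lower bounds hold even if each fragment is allowed its own measurement or ensemble.

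### A. Antisymmetric states

The first model is a familiar one [21]. Let $n\ge d-1$, and give each fragment $d$ levels and an additional blank level. Choose $d-1$ fragments uniformly at random and place them, together with $S$, in the totally antisymmetric state. Leave the others blank.

Let $Z$ swap $S$ with the $d$ ordinary levels of $E_j$ and vanish on the blank level. Then $\langle Z\rangle=-(d-1)/n$. Every classical model therefore has

$$
\varepsilon_j\ge\frac{d-1}{2n}\quad\text{for all }j.
$$

Thus Eq. (3) and the rate $d/n$ for extendible states are optimal up to a constant.

### B. A shared excitation

For channels, different fragments can be tested with different inputs. The second model uses this freedom. Its building block is a single excitation shared by many parties, as in a $W$ state [22].

Let $d_1=\lfloor d/2\rfloor$, let $m\ge1$ be an integer, and put $\nu=\min\{m,d_1\}$. Choose two disjoint groups of $d_1$ levels of $S$, labeled $a$ and $b$, and join them by a $\nu$-regular bipartite graph. To each edge $(a,b)$ attach $m$ fragments $(a,b,i)$, each with levels $|0\rangle$, $|1\rangle$, and a blank. There are $n=d_1\nu m$ fragments.

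Let $|\Phi_a\rangle$ be the state in which all fragments on edges at $a$ are in $|0\rangle$ and all others are blank. Let $|\Phi_{abi}\rangle$ be obtained from it by raising fragment $(a,b,i)$ to $|1\rangle$. These states are orthonormal. We define $\Lambda$ by the isometry

$$
|a\rangle\longrightarrow|\Phi_a\rangle,\qquad
|b\rangle\longrightarrow\frac1{\sqrt{\nu m}}\sum_{a\sim b}\sum_{i=1}^m|\Phi_{abi}\rangle.
$$

If $d$ is odd, the remaining level is sent to the state with all fragments blank.

To test fragment $(a,b,i)$, we entangle the system with a reference qubit in the state $(|0\rangle|a\rangle+|1\rangle|b\rangle)/\sqrt2$. The nonblank block of the final state of reference and fragment is

$$
\frac12\Big(|\zeta\rangle\langle\zeta|+\frac{m-1}{\nu m}|10\rangle\langle10|\Big),\qquad
|\zeta\rangle=|00\rangle+\frac{|11\rangle}{\sqrt{\nu m}}.
$$

With $\beta=\sqrt{\nu/m}\le1$, take

$$
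Z=|01\rangle\langle01|+\beta^2|10\rangle\langle10|-\beta\big(|00\rangle\langle11|+|11\rangle\langle00|\big).
$$

This is the partial transpose of a positive operator, so it is nonnegative on product states. Also $\|Z\|=1$, and

$$
\langle Z\rangle=\frac12\Big(\frac{m-1}{m^2}-\frac2m\Big)\le-\frac1{2m}.
$$

A channel $\mathcal E_j$ of the form (1) leaves reference and fragment in a separable state. Hence *all $d_1\nu m$ fragments have error at least $1/(4m)$ in every classical model.*

For $m=d_1$ there are $d_1^3$ fragments, and their errors add up to at least $d_1^2/4$. Further trivial fragments can be added at will. This shows that Eq. (4) is optimal up to a constant.

Given $\varepsilon\le1/8$, choose instead $m=\lfloor1/(8\varepsilon)\rfloor\ge1/(16\varepsilon)$. All errors are then at least $2\varepsilon$. Since $d_1\ge d/3$, the number of fragments is

$$
d_1m\min\{m,d_1\}\ge\min\Big\{\frac d{768\,\varepsilon^2},\frac{d^2}{144\,\varepsilon}\Big\}.
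$$

This completes the proof of Eq. (6).

## VI. Sum rules and quantum Darwinism

What do these results say about the emergence of classicality? They show that the picture of environmental monitoring holds for all but a few fragments, whatever the interaction. At a fixed tolerance, the worst-case number of exceptions is proportional to $d$, up to logarithms. As the tolerance is reduced, this number grows as $1/\varepsilon^2$ at first. It crosses over to $1/\varepsilon$ near $\varepsilon=1/d$, where the budget in Eq. (4) is exhausted.

Two questions remain open. First, we do not know whether the factor $\ln^3(4d)$ in Eq. (6) is needed. For $\varepsilon\lesssim1/d$, and for states, the upper and lower bounds agree up to constants.

The second question concerns overlapping groups of fragments. Our results apply directly to any disjoint groups, since the size of a fragment is unrestricted. Take a maximal disjoint family of groups of $r$ fragments whose channels are each farther than $\varepsilon$ from every measure-and-prepare channel. Removing this family excludes at most $rN(d,\varepsilon)$ fragments, and every remaining group of $r$ fragments is within $\varepsilon$ of such a channel. The measurement may, however, depend on the group. For a *single* measurement serving all overlapping groups at once, we have not improved on Refs. [5,6].

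Finally, the sum rules concern what Ref. [4] calls the objectivity of observables. They do not imply that the records are informative, or that the measurement is projective. These features depend on the particular interaction. Nor do they bear on why individual outcomes occur, a problem that decoherence leaves open [1].

## References

[1] M. Schlosshauer, "The quantum-to-classical transition and decoherence," arXiv:1404.2635 (2014).

[2] H. D. Zeh, Found. Phys. **1**, 69 (1970); W. H. Zurek, Phys. Rev. D **24**, 1516 (1981).

[3] H. Ollivier, D. Poulin, W. H. Zurek, Phys. Rev. Lett. **93**, 220401 (2004); W. H. Zurek, Nature Phys. **5**, 181 (2009).

[4] F. G. S. L. Brandão, M. Piani, P. Horodecki, Nature Commun. **6**, 7908 (2015); arXiv:1310.8640.

[5] X.-L. Qi, D. Ranard, Quantum **5**, 555 (2021); arXiv:2001.01507.

[6] W. H. G. Corrêa, L. Lami, C. Palazuelos, "Maximal gap between local and global distinguishability of bipartite quantum states," arXiv:2110.04387 (2021).

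[7] P. A. Knott, T. Tufarelli, M. Piani, G. Adesso, Phys. Rev. Lett. **121**, 160401 (2018); E. Colafranceschi, L. Lami, G. Adesso, T. Tufarelli, arXiv:2003.08153 (2020).

[8] G. Chiribella, G. M. D'Ariano, Phys. Rev. Lett. **97**, 250503 (2006); M. Christandl, R. König, G. Mitchison, R. Renner, Commun. Math. Phys. **273**, 473 (2007).

[9] F. G. S. L. Brandão, M. Christandl, J. Yard, Commun. Math. Phys. **306**, 805 (2011); F. G. Jeronimo, P. Wu, H. Xu, "A quantum de Finetti theorem for full LOCC," arXiv:2612.22902 (2026).

[10] F. G. Jeronimo, P. Wu, H. Xu, "Optimal quantum de Finetti theorems via argmax rounding," arXiv:2608.02590 (2026).

[11] J. Watrous, Theory Comput. **5**, 217 (2009).

[12] M. Sion, Pacific J. Math. **8**, 171 (1958).

[13] J.-P. Demailly, *Complex Analytic and Differential Geometry* (Institut Fourier, Grenoble, 2012), Chap. VII.

[14] P. D. Lax, L. Nirenberg, Commun. Pure Appl. Math. **19**, 473 (1966).

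[15] E. Oja, J. Math. Biol. **15**, 267 (1982).

[16] F. G. S. L. Brandão, A. W. Harrow, Commun. Math. Phys. **342**, 47 (2016).

[17] I. Carusotto, Y. Castin, J. Dalibard, Phys. Rev. A **63**, 023606 (2001).

[18] A. Maurer, "A vector-contraction inequality for Rademacher complexities," in *Algorithmic Learning Theory* (Springer, 2016), p. 3.

[19] R. Vershynin, *High-Dimensional Probability* (Cambridge University Press, 2018), Theorem 7.2.11.

[20] J. A. Tropp, Found. Trends Mach. Learn. **8**, 1 (2015), Theorem 4.1.1.

[21] P. D. Johnson, L. Viola, Phys. Rev. A **88**, 032323 (2013).

[22] M. Koashi, V. Bužek, N. Imoto, Phys. Rev. A **62**, 050302 (2000).
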